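\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\begin{document}

\title{Almost sure turbulent dynamo and ill-posedness of the vector advection equation by rough stochastic perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A passive magnetic field in $\R^3$ is advected by isotropic, mirror symmetric Kraichnan noise of H\"older exponent $\alpha<1$. For $\alpha$ close to one and small resistivity $\eta$, we prove that every non-zero field grows \emph{almost surely} at an exponential rate of order $\eta^{-(1-\alpha)/\alpha}$, the order predicted by Kazantsev's theory for the mean energy. For $\eta=0$ no solution with a finite first moment exists on any time interval. For every $\alpha\in(0,1)$, including Kolmogorov's value $2/3$, the same happens, along a sequence of resistivities, for a noise whose spectrum is comparable to Kraichnan's.
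\end{abstract}

\section{Introduction}

Let $B$ be a random divergence free vector field on $\R^3$ which obeys the stochastic vector advection, or induction, equation
\begin{equation}\label{strat}
dB+[v,B]\,dt+\sum_{k}[\sigma_k,B]\circ dW^k_t=\eta\Delta B\,dt,\qquad [u,B]=u\cdot\nabla B-B\cdot\nabla u .
\end{equation}
Here $\eta\ge0$ is the resistivity, $v$ is a deterministic mean flow, and the turbulent part $W=\sum_k\sigma_kW^k$ of the velocity has covariance
\begin{equation}\label{cov}
\sum_k\sigma_k(x)\otimes\sigma_k(y)=Q(x-y)=\int e^{iq\cdot(x-y)}\rho(q)\,\Pi_q\,dq ,
\end{equation}
where $\rho$ is radial and $\Pi_q$ is the projection on $q^\perp$. The basic example is the Kraichnan spectrum
\begin{equation}\label{kr}
\rho(q)=\jb{q}^{-3-2\alpha},\qquad \jb{q}=(1+|q|^2)^{1/2}.
\end{equation}

Flandoli and Olivera \cite{FO}, after \cite{FMN}, proved that a non-degenerate noise with $Q\in C^2_b$ makes (\ref{strat}) with $\eta=0$ well posed, even for $v\in L^\infty_tL^p_x$, $p>3$. For (\ref{kr}) their assumption means $\alpha>1$. The turbulent flows that motivate the model have $\alpha<1$, Kolmogorov scaling being $\alpha=2/3$. Then $\nabla W$ is only a distribution and there is no flow of maps \cite{LR}. For $\alpha<1/2$ and $v=0$, Bagnara, Grotto and Maurelli \cite{BGM} proved that the equation is still well posed, in negative Sobolev spaces. For $\alpha>1/2$, Kazantsev's closed equation for the two-point function predicts that the \emph{mean} energy grows at a rate of order $\eta^{-(1-\alpha)/\alpha}$, see \cite{Kaz,Ver,Vin,BC}. This is the small-scale turbulent dynamo at zero magnetic Prandtl number.

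Second moments may be carried by rare events: a geometric Brownian motion can grow in mean square and decay almost surely. Kazantsev's computation therefore does not tell whether an individual realization of the turbulence is a dynamo. Nor does it exclude that the equation with $\eta=0$ has solutions of infinite variance. We address these two questions, with the following results.

\begin{itemize}
\item[i)] For (\ref{kr}) with $\alpha_0<\alpha<1$ and every small $\eta$, each non-zero initial field grows almost surely at a rate of exact order $\eta^{-(1-\alpha)/\alpha}$ (Theorem \ref{T1}).
\item[ii)] For the same noise and $\eta=0$, there is no solution with a finite first moment, even for $v=0$ and smooth data (Theorem \ref{T2}). A first moment is what is needed to form the averages against stochastic exponentials on which the notion of solution in \cite{FO} rests.
\item[iii)] For every $\alpha\in(0,1)$, both phenomena occur for a spectrum which is bounded above and below by multiples of (\ref{kr}), the first one along a sequence $\eta_j\to0$ (Theorem \ref{T3}).
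\end{itemize}

To our knowledge these are the first almost sure dynamo theorems for a homogeneous isotropic flow that is not Lipschitz. Their main limitation is that $\alpha_0$ is not explicit. For the pure power law (\ref{kr}) we reach neither the mean square threshold $1/2$ nor the value $2/3$. We also do not exclude solutions without a first moment.

Let us comment on related work. Baxendale and Rozovskii \cite{BR} studied growth and intermittency for smooth noise. Fast dynamos on the torus were constructed recently by Coti Zelati, Sorella and Villringer \cite{CSV1,CSV2} and, in an almost sure form, by Rowan \cite{Row}. Their velocities are specially designed and at least Lipschitz, so the growth rates stay bounded as $\eta\to0$. Rough dynamos have been built by convex integration in \cite{DFLM}.

Several ideas used below have earlier origins. The gain of energy comes from the mechanism found by Zeldovich, Ruzmaikin, Molchanov and Sokoloff \cite{ZRMS} for \emph{linear} velocity fields, see also \cite{CFKV}. The use of transfer from high to low frequencies to exclude fast decay is due to \cite{HR,HPRY}, and Gaussian chaos expansions are used for that purpose in \cite{HPRY}. Averaging a part of the noise to create diffusion is the filtering of Le Jan and Raimond \cite{LR}.

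The proof splits the noise at a wave number near the resistive one. The large scales generate a flow which is $C^1$-close to a linear one on an exponentially large ball, and we show by a cone argument that it stretches flux rings without cancellation. The small scales keep creating such rings out of any given field. They are weak, so the solution is nearly a polynomial in them, and an anti-concentration inequality turns a conditional second moment into a typical value. A Lyapunov function controls the loss on the exceptional events.

Section \ref{S2} contains the definitions and statements, and Section \ref{S3} the scaling and the energy inequalities. The large-scale flow is studied in Section \ref{S4}. We prove almost sure growth in Section \ref{S5} and non-existence in Section \ref{S6}.

\section{Main results}\label{S2}

For a positive radial weight $m$ we set $\|B\|_m^2=\int m(\xi)|\hat B(\xi)|^2d\xi$ and call $H_m$ the corresponding Hilbert space of divergence free fields. Initial conditions are deterministic and divergence free.

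\subsection{It\^o formulation}

Put $L_kB=-[\sigma_k,B]=\curl(\sigma_k\times B)$. For smooth $Q$ of the form (\ref{cov}) one has $\frac12\sum_kL_k^2=\kappa\Delta$, with $\kappa=\frac13\int\rho$. Hence (\ref{strat}) reads
\begin{equation}\label{ito}
dB=\big((\eta+\kappa)\Delta B-[v,B]\big)\,dt+\sum_kL_kB\,dW^k_t .
\end{equation}
For rough noise we take (\ref{ito}) as the meaning of (\ref{strat}), as in \cite{BGM}.

\subsection{Structure and assumptions on the coefficients}

We take for $(\sigma_k)$ an orthonormal basis of the Cameron--Martin space of $W$. This is the space of divergence free fields with squared norm $(2\pi)^{-3}\int|\hat\sigma|^2/\rho$.

If $\rho=\rho_1+\rho_2$, we can write $W=W_1+W_2$ with independent Wiener processes of spectra $\rho_1,\rho_2$. To do so, enlarge the filtered space by an independent copy $\tilde W$ of $W$, and set $W_1=h(D)W+\sqrt{h(1-h)}(D)\tilde W$ with $h=\rho_1/\rho$.

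We assume that $\rho$, seen as a function of $r=|q|$, is positive and continuous and that, for some $a\in(0,1)$,
\begin{equation}\label{reg}
r^5\rho(r)\ \text{is non-decreasing},\qquad \jb{r}^{3+2a}\rho(r)\ \text{is non-increasing}.
\end{equation}
The spectrum (\ref{kr}) satisfies this when $a\le\alpha\le1$. For $K\ge1$ we define
\[
S(K)=\frac1{15}\int_{|q|\le K}|q|^2\rho(q)\,dq,\qquad \eps(K)=\frac{K^5\rho(K)}{S(K)}.
\]
Thus $S(K)$ is the strain rate of the eddies larger than $1/K$, and $\eps(K)$ measures the share of the last octave in it.

The field $v(t,x)$ is measurable, divergence free, and bounded on $[0,\infty)\times\R^3$ together with each of its space derivatives. We write $|v|_*=\max_{1\le j\le j_0}\|\nabla^jv\|_\infty$, where $j_0$ is the absolute integer needed in (\ref{comm}) below.

\subsection{Definition of solution and statements}

\begin{definition}
A \emph{solution} on $[0,T]$ is a progressively measurable process $B$, with paths in $L^2(0,T;H_\rho)$, which satisfies the integral form of (\ref{ito}) in the sense of distributions. It is \emph{integrable} if
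\[
\E\Big(\int_0^T\|B_t\|_\rho^2\,dt\Big)^{1/2}<\infty .
\]
\end{definition}

The filtration need not be generated by $W$. For (\ref{kr}), the norm of $H_\rho$ is that of $H^{-3/2-\alpha}$. This is the natural space: the computation in Lemma \ref{energy} gives $\sum_k\|L_kB\|^2_{H^{-5}}\asymp\|B\|_\rho^2$.

\begin{theorem}\label{T1}
There is $\alpha_0<1$ with the following property. Let $\rho$ be given by (\ref{kr}) with $\alpha\in(\alpha_0,1)$. Then there are $c,C>0$, depending only on $\alpha$, and $\eta_0=\eta_0(\alpha,v)>0$ such that, for $0<\eta<\eta_0$ and every non-zero $B_0\in H^{-1}$, equation (\ref{ito}) has a unique solution $B^\eta$ and, almost surely,
\begin{equation}\label{rate}
c\,\eta^{-\frac{1-\alpha}{\alpha}}\le\liminf_{t\to\infty}\frac{\log\|B^\eta_t\|_{H^{-3/2-\alpha}}}{t}\le\limsup_{t\to\infty}\frac{\log\|B^\eta_t\|_{H^{-1}}}{t}\le C\,\eta^{-\frac{1-\alpha}{\alpha}}.
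\end{equation}
Moreover, for every fixed $t>0$,
\begin{equation}\label{div}
\lim_{\eta\to0}\PP\Big(\|B^\eta_t\|_{H^{-3/2-\alpha}}\ge\exp\big(c\,t\,\eta^{-\frac{1-\alpha}{\alpha}}\big)\Big)=1 .
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Let $\rho$ be as in Theorem \ref{T1} and let $\eta=0$. For every $T>0$ and every non-zero $B_0\in H^{-1}$, equation (\ref{ito}) has no integrable solution on $[0,T]$.
\end{theorem}

\begin{theorem}\label{T3}
For every $\alpha\in(0,1)$ there are a radial spectrum $\rho\asymp\jb{q}^{-3-2\alpha}$, a number $\lambda\in(0,1)$ and a sequence $\eta_j\asymp\lambda^j$ such that the conclusions of Theorem \ref{T1} hold along $(\eta_j)$, and the conclusion of Theorem \ref{T2} holds.
\end{theorem}

The growth statements follow from a criterion which involves a single wave number.

\begin{theorem}\label{T4}
Given $a\in(0,1)$ and $\gamma\in(0,3/2)$, there are $\eps_0,c,C>0$ with the following property. Assume (\ref{reg}), let $K\ge1$, and write $S=S(K)$, $\eps=\eps(K)$. Suppose that
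\[
\eps\le\eps_0,\qquad |v|_*\le\sqrt\eps\,S,\qquad \eta=\sqrt\eps\,S/K^2 .
\]
Then for every non-zero $B_0\in H^{-1}$ there is a unique solution. For every $t_0>0$ it satisfies
\begin{equation}\label{crit}
\PP\Big(\|B_t\|_\rho\ge c\sqrt{\rho(K)}\,e^{\gamma St}\|B_0\|_{H^{-4}}\ \text{for all }t\ge t_0\Big)\ge1-\frac{C\log(1/\eps)}{St_0},
\end{equation}
and $\limsup_{t\to\infty} t^{-1}\log\|B_t\|_{H^{-1}}\le CS$ almost surely.
\end{theorem}

\begin{remark}
The lower bounds hold a fortiori for $\|B_t\|_{L^2}$, and the proof of the upper bounds also covers $(\int_0^t\|B_s\|_{L^2}^2ds)^{1/2}$. For $\alpha<1/2$, Theorem \ref{T3} shows that the well-posedness proved in \cite{BGM} depends on the shape of the spectrum, and not only on its decay exponent.
\end{remark}

\section{Preliminaries on scaling and energy inequalities}\label{S3}

From now on, and until the proofs of Theorems \ref{T1}--\ref{T3}, the constants $c,C$ depend only on $a$. Any further dependence is indicated.

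\subsection{A normal form}\label{SSnormal}

We say that (\ref{ito}) is in \emph{normal form} with parameter $\nu$ if $\eta=\nu$, $|v|_*\le2\sqrt\nu$ and $\rho=\rho^\flat+\rho^\sharp$, where:
\begin{itemize}
\item $\rho^\flat$ is radial, bounded and supported in the unit ball, and
\begin{equation}\label{flat}
0\le\rho^\flat(q)\le2\nu|q|^{-5},\qquad \vartheta:=\frac1{15}\int|q|^2\rho^\flat(q)\,dq\in[1-\nu,1];
\end{equation}
\item $\rho^\sharp=\nu^2w_0$, where $w_0$ is radial, non-increasing and equal to $1$ on the unit ball, with $w_0(2q)\ge w_0(q)/32$ and $w_0(q)\le6|q|^{-3-2a}$.
\end{itemize}
We always take $\nu$ small. We split $W=W^\flat+W^\sharp$ accordingly, use the same superscripts for $\sigma_k,L_k,\kappa$, and let $\G$ be the $\sigma$-field generated by the whole path of $W^\flat$. Notice that $\kappa^\sharp\le C\nu^2$, while no bound on $\kappa^\flat$ is assumed.

In the setting of Theorem \ref{T4}, the field $B(t/S,x/K)$ solves (\ref{ito}) with resistivity $\eta K^2/S$, a mean flow with $|v|_*\le\sqrt\eps$, and spectrum
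\begin{equation}\label{resc}
\frac{K^5\rho(Kq)}{S}=\rho^\flat(q)+\eps w_0(q),\qquad w_0(q)=\frac{\rho(K\max(1,|q|))}{\rho(K)} .
\end{equation}
By (\ref{reg}), $w_0$ has the required properties, and $\rho^\flat$ is supported in the unit ball with $0\le\rho^\flat\le\eps|q|^{-5}$ and $\vartheta=1-4\pi\eps/75$. So the rescaled equation is in normal form with $\nu=\sqrt\eps$.

Until the end of Section \ref{SSiter} the equation is in normal form.

\subsection{Energy inequalities}

Let $w(\xi)=\int_1^2w_0(s\jb{\xi})\varphi(s)\,ds$, where $\varphi\in C_c^\infty(1,2)$ is a fixed probability density. Then $w\asymp w_0$ is smooth and non-increasing, and
\[
c\jb{\xi}^{-5}\le w\le C\jb{\xi}^{-3-2a},\qquad w*w\le Cw .
\]
The last bound holds because one of $|q|$, $|\xi-q|$ is at least $|\xi|/2$. We use the weights
\[
(u_0,\dots,u_4)=(w,\ w^{2/3},\ w^{1/3},\ 1,\ \jb{\xi}^a),\qquad M_j=\frac{u_j}{1+\nu|\xi|^2},\qquad M=M_0 .
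\]
They satisfy $w*u_j\le Cu_j$. This follows from H\"older's inequality for $j\le3$, and from $\int w\jb{q}^adq\le C$ for $j=4$. Also $M_j\le Cu_{j-1}/\nu$ for $j\geq1$, and $M\ge c\jb{\xi}^{-7}$.

Each weight $m\in\{M_0,\dots,M_4,\jb{\xi}^{-10}\}$ satisfies $|\nabla^lm|\le C_l\jb{\xi}^{-l}m$ with absolute constants. Therefore the standard commutator estimate holds: for divergence free $u$,
\begin{equation}\label{comm}
|\langle[u,B],B\rangle_m|\le C|u|_*\|B\|_m^2 .
\end{equation}
Indeed, with $p=\sqrt m$, the operators $[p(D),u\cdot\nabla]p(D)^{-1}$ and $p(D)(\nabla u)p(D)^{-1}$ are bounded on $L^2$ by the Calder\'on--Vaillancourt theorem, and $u\cdot\nabla$ is antisymmetric.

\begin{lemma}\label{energy}
Let $(m,u)=(M_j,u_j)$ for some $j$, and let $B_0\in H_m$. There is a unique solution with paths in $L^2_{loc}([0,\infty);H_u)$, and it is continuous in $H_m$. The drift $\mathcal A_m$ of $\|B\|_m^2$ and the noise terms satisfy
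\begin{gather}
\big|\mathcal A_m+2\|B\|_u^2\big|\le C\nu\|B\|_u^2+C\|B\|_m^2,\label{e1}\\
\sum_k\langle L_k^\flat B,B\rangle_m^2\le C\|B\|_m^4,\qquad\sum_k\|L_k^\sharp B\|_m^2\le C\nu\|B\|_u^2 .\label{e2}
\end{gather}
The same is true if the integrals with respect to $W^\sharp$ are deleted from (\ref{ito}), with $\kappa$ unchanged.

For the full equation and $m=\jb{\xi}^{-10}$, the first bound in (\ref{e2}) holds, and
\begin{equation}\label{e3}
\mathcal A_m\ge c\nu^2\|B\|_w^2-C\|B\|_m^2,\qquad\sum_k\|L_k^\sharp B\|_m^2\le C\nu^2\|B\|_w^2 .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1}. A velocity mode $e\,e^{iq\cdot x}$, $e\perp q$, sends $b\,e^{i\xi\cdot x}$, $b\perp\xi$, to $i\big((b\cdot q)e-(e\cdot\xi)b\big)e^{i(\xi+q)\cdot x}$. Let $\theta$ be the angle between $\xi$ and $q$. The sum of the squared amplitudes, over an orthonormal basis $e$ of $q^\perp$, is
\[
|\xi|^2|b|^2\sin^2\theta+2|b\cdot q|^2\big(1+\xi\cdot q/|q|^2\big).
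\]
The average of $|b\cdot q|^2$ under rotations of $q$ about $\xi$ is $\frac12|b|^2|q|^2\sin^2\theta$. Hence, for any radial spectrum,
\begin{equation}\label{G}
\sum_k\|L_kB\|_m^2=\int G|\hat B|^2d\xi,\quad G(\xi)=\int\rho(q)\sin^2\theta\,\big(|\xi|^2+|q|^2+\xi\cdot q\big)\,m(\xi+q)\,dq .
\end{equation}

\textbf{Step 2} (large scales). We have $2\kappa^\flat=\int\rho^\flat\sin^2\theta\,dq$. Expand $(|\xi|^2+|q|^2+\xi\cdot q)m(\xi+q)$ at $q=0$. The linear term is odd and the remainder is at most $C|q|^2m(\xi)$. Thus
\[
|G^\flat-2\kappa^\flat|\xi|^2m|\le Cm .
\]
Next, by (\ref{cov}), $\sum_k\langle L^\flat_kB,B\rangle_m^2$ is the integral against $\rho^\flat(q)dq$ of $\sum_\sigma\langle[\sigma,B],B\rangle_m^2$, where $\sigma$ runs over the four fields $e\cos(q\cdot x)$, $e\sin(q\cdot x)$. These have $|\sigma|_*\le C|q|$, so (\ref{comm}) gives the first bound in (\ref{e2}). By (\ref{comm}) again, $v$ contributes $O(\|B\|_m^2)$ to the drift.

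\textbf{Step 3} (small scales). Both $|\xi|\sin\theta$ and $|q|\sin\theta$ are at most $|\xi+q|$. So $G^\sharp\le C\nu^2\,w*(|\xi|^2m)$.

For $m=M_j$ this gives $G^\sharp\le C\nu u$. Since $-2\nu|\xi|^2m=-2u+2m$ and $\kappa^\sharp|\xi|^2m\le C\nu u$, we obtain (\ref{e1}) and (\ref{e2}). Inequality (\ref{e1}) is coercivity in the triple $H_u\subset H_m\subset H_u'$. Existence, uniqueness and It\^o's formula then follow from the variational theory \cite{KR}.

For $m=\jb{\xi}^{-10}$ we get $G^\sharp\le C\nu^2w$. We also have
\[
\sin^2\theta\,\big(|\xi|^2+|q|^2+\xi\cdot q\big)\ge\tfrac12|q|^2\sin^2\theta=\tfrac12|\Pi_\xi(\xi+q)|^2 .
\]
Integrating over $|\xi+q|\le1$ gives $G^\sharp\ge c\nu^2w$. The dissipation is absorbed by means of $\nu\jb{\xi}^{-8}\le\jb{\xi}^{-10}+\nu^{5/2}\jb{\xi}^{-5}$. This proves (\ref{e3}).
\end{proof}

By (\ref{e1}), for each $j$,
\begin{equation}\label{super}
e^{-Ct}\|B_t\|_{M_j}^2+\int_0^te^{-Cs}\|B_s\|_{u_j}^2ds\quad\text{is a supermartingale.}
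\end{equation}
Start from $B_0\in H_M$. Using (\ref{super}) and $M_j\le Cu_{j-1}/\nu$, we find successively times $t_1\le\dots\le t_4\le1/2$ with $\E\|B_{t_j}\|_{M_j}^2\le C\nu^{-j}\|B_0\|_M^2$. Therefore
\begin{equation}\label{smooth}
\int_{1/2}^1\E\|B_t\|^2_{H^{a/2}}\,dt\le C\nu^{-4}\|B_0\|_M^2 .
\end{equation}

\subsection{The field cannot decay too fast}

The next bound is uniform in the initial condition, however high its frequencies are.

\begin{lemma}\label{nodecay}
Let $0\ne B_0\in H_M$ and $Y_t=\|B_t\|_M^2$. Then almost surely $Y$ never vanishes, and for all $T>0$
\[
\E\sup_{t\le T}\big|\log(Y_t/Y_0)\big|^2\le C\big(T+\log(1/\nu)\big)^2 .
\]
\end{lemma}

\begin{proof}
We work before the first zero $\zeta$ of $Y$. Put
\[
X=\|B\|^2_{H^{-5}},\qquad z=X/Y\le C,\qquad R=\|B\|_w^2/Y\ge1 .
\]
We treat the two independent noises separately in (\ref{e2}) and (\ref{e3}). With a prime denoting the time derivative, this gives
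\[
\frac{\jb{Y}'}{Y^2}\le C(1+\nu R),\qquad\frac{\jb{X}'}{Y^2}\le C(z^2+\nu^2zR),\qquad\frac{|\jb{X,Y}'|}{Y^2}\le Cz+C\nu^{3/2}z^{1/2}R .
\]
The last term is at most $C\sqrt\nu\,(z+\nu^2)R$. By It\^o's formula, (\ref{e1}) and (\ref{e3}), the drift of $z$ is at least
\[
c\nu^2R+(2-C\nu)zR-Cz-C\sqrt\nu\,(z+\nu^2)R\ \ge\ c_1(z+\nu^2)R-Cz .
\]
Moreover $\jb{z}'\le C(z^2+\nu^2zR+\nu z^2R)$. So, for a constant $L\ge1$, the drift of $V=\log(z+L\nu^2)$ is at least
\[
\frac{c_1(z+\nu^2)-Cz/L-C\nu z}{z+L\nu^2}\,R-C\ \ge\ \frac{c_1}{2L}R-C,
\]
provided that $L$ is large and $\nu$ is small. The values of $V$ lie in an interval of length $2\log(1/\nu)+C$. After localization we get, for $s\le T$,
\[
\E\Big[\int_{s\wedge\zeta}^{T\wedge\zeta}R\,dt\,\Big|\,\mathcal F_s\Big]\le C\big(T+\log(1/\nu)\big).
\]
Using this twice gives $\E(\int_0^{T\wedge\zeta}R\,dt)^2\le C(T+\log(1/\nu))^2$. The absolute value of the drift of $\log Y$ and the rate of its quadratic variation are both at most $CR$. Doob's inequality gives the claimed bound on $[0,T\wedge\zeta)$, and this forces $\zeta=\infty$.
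\end{proof}

\section{Stretching by the large scales}\label{S4}

Fix $A\ge1$ and set
\[
\tau=A\log(1/\nu),\qquad r=\nu^{-1/10}.
\]
The symbol $o(1)$ denotes a quantity which tends to zero as $\nu\to0$, for fixed $a$, $A$ and $\delta$ (a parameter introduced below), uniformly in all other data. In this section $T\in[\tau,\tau+1]$.

Let $U_{s,t}$ be the solution operator of (\ref{ito}) with the $W^\sharp$-integrals deleted. It depends only on the increments of $W^\flat$ in $[s,t]$. It corresponds to the smooth noise $W^\flat$ and the resistivity $\nu'=\nu+\kappa^\sharp$.

Let $\beta$ be an independent Brownian motion in $\R^3$. Let $\Phi^\beta$ be the flow of volume preserving diffeomorphisms \cite{Ku} generated by
\[
dX=v(t,X)\,dt+W^\flat(dt,X)+\sqrt{2\nu'}\,d\beta ,
\]
and let $\Phi^0$ be the flow without the last term. The push-forward of a field by $\Phi^\beta$ solves the ideal equation with noise $W^\flat+\sqrt{2\nu'}\beta$. By uniqueness, its average over $\beta$ is given by $U$.

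We identify test fields $\phi$ with one-forms, and $\curl\phi$ with $d\phi$. For compactly supported $F\in L^2$ we then have, almost surely for all $\phi\in C_c^\infty$,
\begin{equation}\label{FK}
\langle U_{0,T}\curl F,\phi\rangle=\E_\beta\int F\cdot(\Phi_T^\beta)^*d\phi\;dx .
\end{equation}

\subsection{Linearization along a trajectory}

Fix $x_0\in\R^3$ and put
\[
Z_t=\Phi^0_t(x_0),\quad n=\lceil T\rceil,\quad t_j=jT/n,\quad\mu=e^{3\vartheta T/n}\in[2,23],\quad\Lambda=\operatorname{diag}(\mu,1,1/\mu).
\]
Define the recentred maps $\Psi^\beta_j(x)=\Phi^\beta_{t_j,t_{j+1}}(Z_{t_j}+x)-Z_{t_{j+1}}$, and likewise $\Psi^0_j$.

\begin{lemma}\label{lin}
There are $\G$-measurable matrices $P_0,\dots,P_n$ of determinant $\pm1$, an event $\Omega_0\in\G$ of probability $1-o(1)$, and an event $\mathcal N$ with $\PP(\mathcal N)\le C_{A,p}\nu^p$ for every $p$, with the following properties.

The columns $e_1,e_2,e_3$ of $P_0$ are orthonormal, and each of them is uniformly distributed up to sign. Write $P_{j+1}^{-1}\Psi_j^\beta(P_jx)=\Lambda x+f_j^\beta(x)$, and likewise for $\Psi_j^0$. Then on $\Omega_0\setminus\mathcal N$ we have $|P_j^{\pm1}|\le\nu^{-1/100}$, $f_j^0(0)=0$ and, in the maximum norm on $\{|x|_\infty\le e^{6\tau}\}$,
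\[
\operatorname{Lip}f_j^0,\ \operatorname{Lip}f_j^\beta\le\nu^{3/10},\qquad|f_j^\beta-f_j^0|\le\nu^{-1/20}.
\]
The bounds which do not involve $\beta$ hold on all of $\Omega_0$.
\end{lemma}

\begin{proof}
\textbf{Step 1}. By homogeneity and L\'evy's theorem, $H_t=\int_0^t\nabla W^\flat(ds,Z_s)$ is a matrix Brownian motion with
\[
d\jb{H_{il},H_{jm}}=\vartheta\,(4\delta_{ij}\delta_{lm}-\delta_{il}\delta_{jm}-\delta_{im}\delta_{jl})\,dt .
\]
Let $dg=dH\,g$, $g_0=I$. Up to the time change $t\mapsto\vartheta t$, the law of $g$ is universal. It is invariant under conjugation by rotations, $\det g_t=1$, and the Lyapunov exponents are $(\lambda_1,\lambda_2,\lambda_3)=(3\vartheta,0,-3\vartheta)$, see \cite{LJ,BH}.

By Oseledets' theorem \cite{Os}, the orthonormal eigenvectors $e_i$ of $\lim_t(g_t^\top g_t)^{1/2t}$ satisfy $t^{-1}\log|g_te_i|\to\lambda_i$ almost surely. Let $P(t)$ have columns $e^{-\lambda_it}g_te_i$. Its determinant is $\pm1$, so $P(t)$ and its inverse grow subexponentially. Hence, with probability $1-o(1)$,
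\[
\sup_{t\le T}|P(t)^{\pm1}|\le e^{\tau/(100A)}=\nu^{-1/100}.
\]
Put $P_j=P(t_j)$ and $g^{(j)}=g_{t_{j+1}}g_{t_j}^{-1}$. Then $P_{j+1}^{-1}g^{(j)}P_j=\Lambda$.

\textbf{Step 2}. By (\ref{flat}), $\sum_k|\nabla\sigma_k^\flat|^2\le C$, $\sum_k|\nabla^2\sigma_k^\flat|^2\le C\nu$, and
\[
\sum_k|\nabla\sigma_k^\flat(y)-\nabla\sigma_k^\flat(y')|^2\le C\int\rho^\flat|q|^2\min(1,|q|^2|y-y'|^2)\,dq\le C\nu\log(2+|y-y'|).
\]
The first bound shows that, during one step, the trajectory issued from $Z_{t_j}+x$ stays within $C_p(1+|x|)$ of $Z$ in $L^p(\Omega)$. Apply the Burkholder and Gronwall inequalities to the variational equations. For $|x|\le 2e^{7\tau}$ and every $p\ge2$ we obtain
\begin{gather*}
\|D\Psi_j^\beta(x)-g^{(j)}\|_{L^p(\Omega)}+\|D^2\Psi_j^\beta(x)\|_{L^p(\Omega)}\le C_p\sqrt{\nu\tau},\\
\|\Psi_j^\beta(x)-\Psi_j^0(x)\|_{L^p(\Omega)}\le C_p .
\end{gather*}
The first line also holds for $\Psi_j^0$.

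Now use the Sobolev embedding on unit balls, and Markov's inequality with $p$ large. There are at most $Ce^{22\tau}=C\nu^{-22A}$ pairs formed by a ball and a step. So, outside an event $\mathcal N$ as in the statement, for all $j$ and $|x|\le e^{7\tau}$,
\[
|D\Psi_j^\beta-g^{(j)}|,\ |D\Psi_j^0-g^{(j)}|\le\nu^{1/3},\qquad|\Psi_j^\beta-\Psi_j^0|\le\nu^{-1/100}.
\]
Let $\Omega_0$ be the event on which the bounds on $P(t)$ and $D\Psi^0_j$ hold. Conjugation by the $P_j$ gives the claim.
\end{proof}

\subsection{Growth of a flux ring}

\begin{lemma}\label{ring}
Let $F\in L^2(\R^3;\R^3)$ be deterministic and supported in the ball of centre $x_0$ and radius $r$. With probability $1-o(1)$, for $l=0,1$,
\[
\|U_{0,T}\curl F\|_{H^{-4}}\ge\nu e^{3T/2}\left(\Big|\int\Big(\frac{e_2\cdot(x-x_0)}{r}\Big)^le_3\cdot F\,dx\Big|-o(1)\|F\|_{L^1}\right).
\]
\end{lemma}

\begin{proof}
We write initial points as $x_0+P_0x$ and final points as $Z_T+P_ny$. In these coordinates the flow is the composition of the maps $\Lambda+f_j^\beta$, and we use the maximum norm. We work on $\Omega_0$, and in Steps 2 and 3 also outside $\mathcal N$. Orbits starting in $|x|\le4r$ are bounded by $5r\,24^n\le e^{6\tau}$, so Lemma \ref{lin} applies along them. Notice that $n\nu^{3/10}=o(1)$ and $n\nu^{-1/20}=o(1)r$.

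\textbf{Step 1} (a reference curve). The cone $\{|u_2|,|u_3|\le u_1\}$ is invariant under $\Lambda+Df^0_j$. In it, $u_1$ is multiplied by at least $\mu-\nu^{3/10}$ at each step. So $\Phi^0_T$ maps the segment $\{(s,0,0):|s|\le4r\}$ onto the graph of a $1$-Lipschitz function $y_1\mapsto(h_2(y_1),h_3(y_1))$. Its domain contains $[-3r\mu^n,3r\mu^n]$.

\textbf{Step 2} (shadowing). Let $|x|\le r$ and let $y$ be its image under $\Phi_T^\beta$. Then
\[
|y|\le(\mu+\nu^{3/10})^n(r+n\nu^{-1/20})\le2r\mu^n .
\]
Hence some point $(s,0,0)$ is sent by $\Phi^0_T$ to $(y_1,h_2(y_1),h_3(y_1))$. The differences $d^{(j)}$ of the two orbits satisfy
\[
|d^{(j+1)}-\Lambda d^{(j)}|\le\nu^{3/10}|d^{(j)}|+\nu^{-1/20},\qquad d_1^{(n)}=0,\quad d_2^{(0)}=x_2,\quad d_3^{(0)}=x_3 .
\]
Let $d^*=\max_j|d^{(j)}|$ and $E=n(\nu^{3/10}d^*+\nu^{-1/20})$. We solve for the first component backward in time, and for the other two forward. This gives
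\[
|d_1^{(j)}|\le E,\qquad|d_2^{(j)}-x_2|\le E,\qquad|d_3^{(j)}|\le r+E .
\]
Thus $d^*\le r+E$, which implies $d^*\le2r$ and $E=o(1)r$. In particular
\begin{equation}\label{shadow}
y_2-h_2(y_1)=x_2+o(1)r,\qquad|y_3-h_3(y_1)|\le2r .
\end{equation}

\textbf{Step 3} (a test form). Extend $h_i$ to $\R$ by constants, and let $\tilde h_i$ be its mollification at scale one. Put $z_i=(y_i-\tilde h_i(y_1))/r$ for $i=2,3$. Take $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-3,3]$, and define the $\G$-measurable one-form
\[
\phi=\chi\Big(\frac{y_1}{r\mu^n}\Big)\chi(z_2)\chi(z_3)\,\frac{r\,z_2^{l+1}}{l+1}\,dy_1 .
\]
Its $y$-derivatives of order at most four are bounded by $Cr$, and its support has volume at most $Cr^3\mu^n$. In Euclidean coordinates we therefore have
\[
\|\phi\|_{H^4}^2\le\nu^{-1}\mu^n,\qquad\|d\phi\|_\infty\le\nu^{-1}.
\]

By (\ref{shadow}), near the image of $\{|x|\le r\}$ all cut-offs are equal to one. There $d\phi=z_2^l\,dy_2\wedge dy_1$, and $z_2=x_2/r+o(1)$ at the image of $x$.

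The action of $\Lambda$ on two-forms has norm $\mu$, and it multiplies $dy_2\wedge dy_1$ by $\mu$. The action of $\Lambda+Df_j^\beta$ differs from it by at most $C\nu^{3/10}$. So the two $n$-fold products differ by at most $(\mu+C\nu^{3/10})^n-\mu^n=o(1)\mu^n$. Hence, uniformly on the support of $F$,
\begin{equation}\label{pull}
(\Phi_T^\beta)^*d\phi=\mu^n\big((x_2/r)^l\,dx_2\wedge dx_1+o(1)\big).
\end{equation}
The form $dx_2\wedge dx_1$ corresponds to the vector $\pm e_3$, with a sign that does not depend on $\beta$.

\textbf{Step 4}. We have $\E|D\Phi_T^\beta(x)|^4\le Ce^{CT}$. So the contribution of $\mathcal N$ to (\ref{FK}) has expected absolute value at most
\[
C\nu^{-1}e^{CT}\PP(\mathcal N)^{1/2}\|F\|_{L^1}=o(1)\|F\|_{L^1}.
\]
Thus, with probability $1-o(1)$, this contribution is at most $\|F\|_{L^1}$ and $\PP(\mathcal N|\G)\le\nu$. Insert (\ref{pull}) in (\ref{FK}) and divide by $\|\phi\|_{H^4}$. Since $\mu^n=e^{3\vartheta T}\ge e^{3T}/2$, the claim follows.
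\end{proof}

\subsection{Every field generates flux rings}

\begin{proposition}\label{seed}
Let $\delta\in(0,1)$ and $\nu\le\nu_0(a,A,\delta)$. Let $b$ be a deterministic divergence free field with $\|b\|_{H^{a/2}}\le\Gamma\|b\|_{L^2}$, where $\Gamma\ge1$. Then, with probability at least $1-4\delta$,
\[
\sum_k\|U_{0,T}L_k^\sharp b\|_M^2\ge\nu^5\,\Gamma^{-12/a}\,e^{3T}\|b\|_{L^2}^2 .
\]
\end{proposition}

\begin{proof}
Assume $\|b\|_{L^2}=1$. Let $\varrho$ be an even mollifier at scale $\ell=c\Gamma^{-2/a}\le1$, with $c$ so small that $\tilde b=\varrho*b$ has $\|\tilde b\|_{L^2}\ge1/2$. Partition $\R^3$ into cubes $I$ of side $r$ and centre $x_I$, and put
\[
b_I=\|\tilde b\|_{L^2(I)},\qquad b_I^*=\|b\|_{L^2(|x-x_I|\le r)}.
\]
Then $\sum_Ib_I^2\ge1/4$ and $\sum_I(b_I^*)^2\le C$. For each cube we use the frame $(e_i)$ given by Lemma \ref{lin} with $x_0=x_I$.

\textbf{Step 1}. We claim that there are $l\in\{0,1\}$ and a divergence free field $\tilde\sigma$ supported in $I$, both deterministic, with $\|\tilde\sigma\|_{L^2}\le1$ and
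\begin{equation}\label{nd}
\PP\Big(\Big|\int\Big(\frac{e_2\cdot(x-x_I)}r\Big)^le_3\cdot(\tilde\sigma\times\tilde b)\,dx\Big|\ge c_\delta b_I\Big)\ge1-\delta .
\end{equation}
By scaling we may take $r=1$ and $x_I=0$. We look for $\tilde\sigma=\curl\psi$ with $\psi\in H^1_0(I)$. Let $\bar b$ be the mean of $\tilde b$ on $I$, and let $\lambda\le1/2$ be a constant to be chosen.

Suppose first that $\|\tilde b-\bar b\|_{L^2(I)}\ge\lambda b_I$. For a constant vector $e$, since $\operatorname{div}\tilde b=0$,
\[
e\cdot\int\curl\psi\times\tilde b\,dx=\int\psi\cdot(e\cdot\nabla)\tilde b\,dx .
\]
Ne\v cas' inequality \cite{Ne} states that $\|\tilde b-\bar b\|_{L^2(I)}\le C\|\nabla\tilde b\|_{H^{-1}(I)}$. So we can choose $\psi$ with $|\int\tilde\sigma\times\tilde b\,dx|\ge c\lambda b_I$. Since $e_3$ is uniformly distributed, (\ref{nd}) holds with $l=0$.

In the opposite case $|\bar b|\ge b_I/2$. Take a fixed $\psi$ with $\int\psi\ne0$, and $l=1$. Because $e_2\perp e_3$,
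\[
\int(e_2\cdot x)\,e_3\cdot(\curl\psi\times\bar b)\,dx=-(e_2\cdot\bar b)\Big(e_3\cdot\int\psi\,dx\Big).
\]
With probability at least $1-\delta$, this has modulus at least $c_2\delta^2b_I$. Replacing $\bar b$ by $\tilde b$ changes it by at most $\lambda b_I$. The choice $\lambda=c_2\delta^2/2$ proves the claim.

\textbf{Step 2}. Put $\sigma_I=\varrho*\tilde\sigma$ and $F=\sigma_I\times b$. Then $\|\sigma_I\|_{H^3}\le C\ell^{-3}$, $F$ is supported in $\{|x-x_I|\le r\}$, and $\|F\|_{L^1}\le b_I^*$. Replacing $\tilde\sigma\times\tilde b$ by $F$ changes the integral in (\ref{nd}) by at most $Cb_I^*/r$, as one sees by moving the mollifier.

Write $\mathcal T\sigma=U_{0,T}\curl(\sigma\times b)$. By Lemma \ref{ring}, each cube satisfies
\[
\|\mathcal T\sigma_I\|_{H^{-4}}\ge\nu e^{3T/2}\big(c_\delta b_I-o(1)b_I^*\big)
\]
with probability at least $1-2\delta$. By Markov's inequality, with probability at least $1-4\delta$ the cubes which satisfy it carry half of $\sum_Ib_I^2$. No independence between cubes is needed here. On this event
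\[
\sum_I\|\mathcal T\sigma_I\|_M^2\ge c_\delta'\nu^2e^{3T}.
\]

\textbf{Step 3}. The $\sigma_I$ split into eight families, each with pairwise disjoint supports. Also $\rho^\sharp\ge c\nu^2\jb{q}^{-5}$. Hence the map $(c_I)\mapsto\sum_Ic_I\sigma_I$, from square summable sequences to the Cameron--Martin space of $W^\sharp$, has norm at most $C\nu^{-1}\ell^{-3}$. By Lemma \ref{energy}, $\mathcal T$ is almost surely a Hilbert--Schmidt operator from that space to $H_M$. Therefore
\[
\sum_I\|\mathcal T\sigma_I\|_M^2\le C\nu^{-2}\ell^{-6}\sum_k\|U_{0,T}L_k^\sharp b\|_M^2 .
\]
Comparing with Step 2 gives the result for small $\nu$.
\end{proof}

\section{Almost sure growth}\label{S5}

\subsection{Growth over one time block}

We use the inequality of Carbery and Wright \cite[Theorem 8]{CW}: if $p$ is a non-zero polynomial of degree at most $d$ in finitely many independent Gaussian variables, then
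\begin{equation}\label{CW}
\PP\big(|p|\le\lambda\,\E|p|\big)\le Cd\,\lambda^{1/d}\qquad(\lambda>0),
\end{equation}
with an absolute constant. By approximation, it holds for every non-zero element of the sum of the Wiener chaoses of order at most $d$. Recall that $Y_t=\|B_t\|_M^2$.

\begin{proposition}\label{block}
For every $\delta_0\in(0,1)$ there are $A\ge1$ and $\nu_0>0$ such that, for $\nu\le\nu_0$, $\tau=A\log(1/\nu)$ and every non-zero $B_0\in H_M$,
\[
\PP\big(Y_{\tau+1}\ge e^{(3-\delta_0)\tau}Y_0\big)\ge1-\delta_0 .
\]
\end{proposition}

\begin{proof}
Let $Y_0=1$, $T=\tau+1$ and $\delta=\delta_0/100$.

\textbf{Step 1} (the conditional second moment). The process $W^\sharp$ remains a Wiener process when $\G$ is added to the natural filtration. In this larger filtration Duhamel's formula holds:
\begin{equation}\label{duh}
B_T=U_{0,T}B_0+\sum_k\int_0^TU_{t,T}L_k^\sharp B_t\,dW_t^{\sharp,k}.
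\end{equation}
To check it, multiply by a stochastic exponential of $W^\flat$ and average over $W^\flat$, as in \cite{FO}. This reduces (\ref{duh}) to the usual formula for a deterministic parabolic propagator. The conditional It\^o isometry gives
\[
\E[Y_T|\G]\ge\E[\Theta|\G],\qquad\Theta=\int_{1/2}^1\sum_k\|U_{t,T}L_k^\sharp B_t\|_M^2\,dt .
\]

By Lemma \ref{nodecay} there is $p=p(a,\delta)\ge5$, independent of $A$, such that $\inf_{t\le1}Y_t\ge\nu^p$ with probability at least $1-\delta$. We combine this with (\ref{smooth}). Outside a subset of $[1/2,1]\times\Omega$ of measure $\delta$ we get
\[
\|B_t\|_{L^2}^2\ge c\nu^p,\qquad\|B_t\|_{H^{a/2}}^2\le\nu^{-p}.
\]
The field $B_t$ is independent of $U_{t,T}$. So Proposition \ref{seed} applies on $[t,T]$, with $b=B_t$ and $\Gamma=C\nu^{-p}$. It follows that the integrand of $\Theta$ is at least $8\nu^{C_1p}e^{3\tau}$ outside a set of measure $3\delta$, where $C_1=C_1(a)$. Two applications of Markov's inequality give
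\begin{equation}\label{cond}
\PP\big(\E[Y_T|\G]\ge\nu^{C_1p}e^{3\tau}\big)\ge1-24\delta .
\end{equation}
We now fix $A=\max\{1,(C_1p+2)/\delta_0\}$, so that $\nu^{C_1p}e^{3\tau}\ge\nu^{-2}e^{(3-\delta_0)\tau}$.

\textbf{Step 2} (polynomial approximation). Let $B^{(0)}_t=U_{0,t}B_0$ and
\[
B_t^{(j)}=\sum_k\int_0^tU_{s,t}L_k^\sharp B_s^{(j-1)}dW_s^{\sharp,k}.
\]
Given $\G$, the variable $B_T^{(j)}$ lies in the $j$-th $H_M$-valued Wiener chaos of $W^\sharp$. For a process $V$ put
\[
\mathcal E(V)=e^{-CT}\E\|V_T\|_M^2+\int_0^Te^{-Ct}\E\|V_t\|_w^2\,dt .
\]
By (\ref{e1}) and (\ref{e2}), $\mathcal E(B^{(0)})\le1$ and $\mathcal E(B^{(j)})\le C\nu\,\mathcal E(B^{(j-1)})$.

Let $B^{\le J}=\sum_{j\le J}B^{(j)}$. The difference $B-B^{\le J}$ solves the full equation, with zero initial condition and the forcing $\sum_kL_k^\sharp B^{(J)}dW^{\sharp,k}$. The same estimate therefore gives
\begin{equation}\label{rem}
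\E\|B_T-B_T^{\le J}\|_M^2\le(C\nu)^{J+1}e^{CT}\le\nu
\end{equation}
for small $\nu$. Here $J$ depends only on $a$ and $A$, because $e^{CT}=e^C\nu^{-CA}$.

\textbf{Step 3} (anti-concentration). Given $\G$, the variable $\|B_T^{\le J}\|_M^2$ lies in the sum of the chaoses of order at most $2J$. By (\ref{CW}), outside an event of probability $CJ\nu^{1/(2J)}=o(1)$,
\[
\|B_T^{\le J}\|_M^2\ge\nu\,\E\big[\|B_T^{\le J}\|_M^2\,\big|\,\G\big].
\]
By (\ref{rem}), with probability $1-o(1)$ both $\|B_T-B_T^{\le J}\|_M^2$ and its conditional expectation are at most $1$. Together with (\ref{cond}), this gives $Y_T\ge c\nu^{-1}e^{(3-\delta_0)\tau}$ with probability at least $1-24\delta-o(1)$.
\end{proof}

\subsection{Iteration}\label{SSiter}

\begin{proposition}\label{iter}
For $\gamma\in(0,3/2)$ there are $\nu_0,C_\gamma>0$, depending only on $a$ and $\gamma$, such that for $\nu\le\nu_0$, every non-zero $B_0\in H_M$ and every $t_0>0$,
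\[
\PP\big(\|B_t\|_M\ge e^{\gamma t}\|B_0\|_M\ \text{for all }t\ge t_0\big)\ge1-C_\gamma\frac{\log(1/\nu)}{t_0}.
\]
\end{proposition}

\begin{proof}
Fix $\gamma'\in(\gamma,3/2)$. Let $T=\tau+1$, with $\tau$ given by Proposition \ref{block}, and put
\[
\zeta_j=\log\frac{Y_{(j+1)T}}{Y_{jT}},\qquad\zeta_j^*=\sup_{jT\le t\le(j+1)T}\Big|\log\frac{Y_t}{Y_{jT}}\Big| .
\]
The normal form is invariant under time shifts. So the Markov property and Lemma \ref{nodecay} give $\E[(\zeta_j^*)^2|\mathcal F_{jT}]\le CT^2$, with $C$ independent of $A$. By Proposition \ref{block} and the Cauchy--Schwarz inequality,
\[
\E[\zeta_j|\mathcal F_{jT}]\ge(1-\delta_0)(3-\delta_0)\tau-C\sqrt{\delta_0}\,T\ge2\gamma'T,
\]
if first $\delta_0$ and then $\nu$ are small.

Let $N_n=\sum_{j<n}(\zeta_j-\E[\zeta_j|\mathcal F_{jT}])$ and $\lambda=(\gamma'-\gamma)/2$. Use Doob's inequality for $N_n$ on dyadic ranges of $n$, and Chebyshev's inequality for $\zeta_n^*$. This gives
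\[
\PP\big(|N_n|>\lambda nT\ \text{or}\ \zeta_n^*>\lambda nT\ \text{for some }n\ge n_0\big)\le\frac{C}{\lambda^2n_0}.
\]
Outside this event, for $n\ge n_0\ge C_\gamma$ and $t\in[nT,(n+1)T]$, we have $\log(Y_t/Y_0)\ge(\gamma+\gamma')nT\ge2\gamma t$. Take $n_0=\lfloor t_0/T\rfloor$. If $n_0<C_\gamma$, the claim is trivial after the constant is enlarged.
\end{proof}

\subsection{Return to the original variables}\label{SSreturn}

\begin{proof}[Proof of Theorem \ref{T4}]
Rescale as in Section \ref{SSnormal}, with $\nu=\sqrt\eps$. The spaces $H_\rho$ and $H^{-1}$ become $H_w$ and $H_{M_3}$, with equivalent norms. So Lemma \ref{energy} gives existence and uniqueness. A non-negative supermartingale is almost surely bounded, and thus (\ref{super}) with $j=3$ gives the upper bound.

In the original variables the weight $M$ becomes $M(\xi/K)$, and
\begin{equation}\label{cmp}
c\jb{\xi}^{-8}\le M(\xi/K)\le C\rho(\xi)/\rho(K).
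\end{equation}
Hence Proposition \ref{iter} gives (\ref{crit}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $a=1/2$ and $\gamma=1$. For (\ref{kr}), as $K\to\infty$,
\[
S(K)\sim\frac{2\pi}{15(1-\alpha)}K^{2-2\alpha},\qquad\eps(K)\to\frac{15(1-\alpha)}{2\pi}.
\]
Choose $\alpha_0\ge1/2$ so that this limit is less than $\eps_0$ for $\alpha>\alpha_0$. Then the conditions on $\eps$ and $v$ in Theorem \ref{T4} hold for all large $K$.

The function $\sqrt{\eps(K)}S(K)/K^2$ is continuous and comparable to $K^{-2\alpha}$. So every small $\eta$ is attained, at some $K\asymp\eta^{-1/(2\alpha)}$, and then $S(K)\asymp\eta^{-(1-\alpha)/\alpha}$. Letting $t_0\to\infty$ in (\ref{crit}) gives (\ref{rate}). Taking $t_0=t$ and letting $\eta\to0$ gives (\ref{div}), because $\rho(K)$ decays only polynomially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}, growth]
Let $f$ be a continuous periodic function which has slope $-(2-2\alpha)$ on intervals of length $L$, and slope $\alpha$ on the complementary intervals. Put
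\[
\rho(q)=\jb{q}^{-3-2\alpha}\exp f(\log\jb{q}).
\]
Then $\rho\asymp\jb{q}^{-3-2\alpha}$, and (\ref{reg}) holds with $a=\alpha/2$ for every $L$.

Let $\log\jb{K_j}$ be the successive right endpoints of the intervals of the first kind. The function $\jb{q}^5\rho(q)$ is constant on $e^{-L}K_j\le|q|\le K_j$. Hence $\limsup_j\eps(K_j)\le15/(4\pi L)$. Fix $L$ so large that this is less than the $\eps_0$ of Theorem \ref{T4}, with $\gamma=1$. Then $S(K_j)\asymp K_j^{2-2\alpha}$ and $\eps(K_j)\asymp1$. The previous proof applies with $\eta_j=\sqrt{\eps(K_j)}S(K_j)/K_j^2\asymp K_j^{-2\alpha}$.
\end{proof}

\section{Non-existence}\label{S6}

\begin{proof}[Proof of Theorem \ref{T2} and end of the proof of Theorem \ref{T3}]
Suppose that $B$ is an integrable solution on $[0,T]$ with $\eta=0$ and $B_0\ne0$. In both cases Section \ref{SSreturn} provides a sequence $K\to\infty$ along which $S=S(K)\asymp K^{2-2\alpha}$, while $\eps=\eps(K)\le\eps_0$ stays bounded away from zero. Fix a large $K$ in this sequence and rescale as in (\ref{resc}).

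\textbf{Step 1} (splitting the noise). Let $c_0=\frac13\int w_0\ge1$. Define $\nu\in(0,\sqrt\eps)$ by $\nu=c_0(\eps-\nu^2)$. Then $\eps\le2\nu$. After enlarging the probability space, write $W=W_1+W_2$ with independent Wiener processes of spectra
\[
\rho_1=\rho^\flat+\nu^2w_0,\qquad\rho_2=(\eps-\nu^2)w_0 .
\]
The contribution of $W_2$ to $\kappa$ is exactly $\nu$.

\textbf{Step 2} (averaging). Let $\bar B_t=\E[B_t|W_1]$. Future increments of $W_1$ are independent of $\mathcal F_t$, so $\bar B$ is adapted to $W_1$. We take the conditional expectation in (\ref{ito}). The $W_2$-integral disappears, and the $W_1$-integral becomes the same integral with $\bar B$ in place of $B$.

Both facts are clear for bounded simple integrands. They extend to integrands in $L^1(\Omega;L^2_tH_w)$, by Davis' inequality, the bound $\sum_k\|L_kB\|_{H^{-5}}^2\le C_K\|B\|_w^2$, and the fact that conditional expectation is a contraction of that space.

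Thus $\bar B$ has paths in $L^2_tH_w$ and solves (\ref{ito}) with noise $W_1$ and resistivity $\nu$. This equation is in normal form with parameter $\nu\le\sqrt{\eps_0}$. By uniqueness, $\bar B$ is the solution to which Proposition \ref{iter} applies.

\textbf{Step 3} (conclusion). We return to the original variables. Apply Proposition \ref{iter} with $\gamma=1$, and use (\ref{cmp}). Since $\log(1/\nu)\le\log(2/\eps)$ is bounded and $S\to\infty$, for large $K$ we have with probability at least $1/2$
\[
\int_{T/2}^T\|\bar B_t\|_\rho^2\,dt\ge c\,T\rho(K)\,e^{ST}\|B_0\|_{H^{-4}}^2 .
\]
The right-hand side tends to infinity with $K$. On the other hand, by Jensen's inequality,
\[
\E\Big(\int_0^T\|\bar B_t\|_\rho^2\,dt\Big)^{1/2}\le\E\Big(\int_0^T\|B_t\|_\rho^2\,dt\Big)^{1/2},
\]
which is finite and does not depend on $K$. This is a contradiction.
\end{proof}

\end{document}
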